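\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[shortlabels]{enumitem}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}
\setlist{itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\newcommand{\local}{\ensuremath{\mathsf{LOCAL}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}:}

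\title{Optimal Distributed Maximal Matching in Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized \local{} algorithm that computes a maximal matching of any $n$-vertex regular graph in $O(\sqrt{\log n})$ rounds, whatever its degree $\Delta$. Our results compare with earlier work as follows:
\begin{itemize}
\item The bound matches the $\Omega(\sqrt{\log n})$ lower bound of Khoury and Schild [FOCS'25], and so settles the randomized complexity of the problem on regular graphs. For large $\Delta$, the best published upper bound was the $O(\log n)$ of Israeli and Itai [IPL'86].
\item For every $\rho\ge1$, we find in $O(\rho)$ rounds a matching of a regular graph in which each vertex has at most $n^{1/\rho}\polylog n$ unmatched neighbors. For $\Delta=n^{\Omega(1)}$, this leaves only a $\Delta^{-0.99}$ fraction of the vertices unmatched after $O(1)$ rounds. The algorithm of Khoury, Purohit, Schild, and Wang [arXiv'25] takes $O(\log(1/\eps))$ rounds to reach a fraction $\eps$.
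\item Both results follow from a nearly lossless procedure for rounding fractional matchings with small entries, which works in arbitrary graphs.
\end{itemize}
\end{abstract}

\section{Introduction}
Maximal matching is one of the basic symmetry-breaking problems of distributed computing. It has been known since 1986 that randomized algorithms solve it in $O(\log n)$ rounds~\cite{II86,Luby86,ABI86}. The strongest lower bound is $\Omega(\sqrt{\log n})$, and it is proved on regular graphs~\cite{KS25}.

For the closely related maximal independent set (MIS) problem, the same quadratic gap was recently closed, up to a $\log\log n$ factor, in favor of the upper bound~\cite{KS26}. The hard instances are dense and nearly regular. That paper asks for the complexity of maximal matching~\cite[Problem~3]{KS26}. In this work we answer the question for regular graphs, where it is the lower bound that is tight. Our algorithm also handles some irregular graphs, but the question for general graphs remains open.

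\subsection{The Model}
We work in the \local{} model~\cite{Linial92}. The network is a simple graph $G=(V,E)$ on $n$ vertices, which have distinct $O(\log n)$-bit identifiers, private random bits, and knowledge of $n$. In each synchronous round, a vertex may send an arbitrary message to each of its neighbors. At the end, every vertex must know which of its edges, if any, is in the matching.

\paragraph{Complexity measure} We count only rounds. Our algorithm uses large messages and exhaustive local search, both of which the model allows. An event holds \emph{with high probability} (w.h.p.) if it has probability at least $1-n^{-c}$, for a constant $c$ that can be chosen arbitrarily large.

\subsection{Related Work}
\paragraph{Maximal Matching}
Barenboim, Elkin, Pettie, and Schneider~\cite{BEPS16} gave a randomized algorithm with round complexity $O(\log\Delta+\poly(\log\log n))$, where $\Delta$ is the maximum degree; see~\cite{GHMN26} for a corrected analysis of its shattering step. For $\Delta=n^{\Omega(1)}$ this is still $O(\log n)$. Kuhn, Moscibroda, and Wattenhofer~\cite{KMW16} proved a lower bound of $\Omega(\sqrt{\log n/\log\log n})$ on irregular graphs. Khoury and Schild~\cite{KS25} proved a lower bound of $\Omega(\log\Delta)$ on $\Delta$-regular graphs with $\Delta\le 2^{O(\sqrt{\log n})}$, which gives $\Omega(\sqrt{\log n})$. A shorter proof appears in~\cite{BCDO25}. Thus, on regular graphs, the open range was that of large degrees.

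\paragraph{Approximate Matching}
Khoury, Purohit, Schild, and Wang~\cite{KPSW25} studied matching in regular graphs. They showed that a $(1+\eps)$-approximation takes $O(\log(1/\eps))$ rounds when $\Delta\ge\poly(1/\eps)$, and that maximal matching has constant node-averaged complexity. The work closest to ours in method is that of Davies-Peck~\cite{DP26}. He computes a $(2+\eps)$-approximate matching of a general graph in $O(\log n/\log^2\log n)$ rounds, using clusters of sublogarithmic radius such that each vertex is adjacent to few of them. His clusters negotiate with their vertices over many iterations, and each iteration costs the cluster radius. Our clusters act only a constant number of times.

\subsection{Our Contributions}
Our main result is proved in Section~\ref{sec:maximal}.

\begin{restatable}{theorem}{thmMain}\label{thm:main}
There is a randomized \local{} algorithm that w.h.p.\ computes a maximal matching of any $n$-vertex regular graph in $O(\sqrt{\log n})$ rounds.

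More generally, $O(\sqrt{\log n}+\log(s+1))$ rounds suffice for any graph of maximum degree $\Delta$ in which every edge has an endpoint of degree at least $\Delta-s$, if $\Delta$ and $s$ are known to the vertices.
\end{restatable}

The case $s=0$ includes all biregular bipartite graphs. Together with the lower bound of~\cite{KS25}, the theorem gives the following.

\begin{corollary}
The randomized \local{} complexity of maximal matching on $n$-vertex regular graphs is $\Theta(\sqrt{\log n})$.
\end{corollary}

The main work, in Sections~\ref{sec:decomposition} and~\ref{sec:rounding}, is a rounding theorem for arbitrary graphs. For a fractional matching $x$, we write $x(v)=\sum_{e\ni v}x_e\le 1$.

\begin{restatable}{theorem}{thmRounding}\label{thm:rounding}
Let $x$ be a fractional matching of an $n$-vertex graph with $x_e\le\alpha$ for all edges $e$, and let $\rho\ge1$. Suppose that each vertex knows $\alpha$, $\rho$, and the values of its edges. There is an $O(\rho)$-round algorithm that w.h.p.\ outputs a matching covering every vertex outside a random set $T$. The set $T$, which is coupled with the execution, contains each vertex $v$ independently, with probability at most
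\[
 \Big(1+\frac1{\log n}\Big)\big(1-x(v)\big)+\alpha\, n^{1/\rho}\polylog n .
\]
\end{restatable}

Applying this with $x_e=1/\Delta$ gives a degree reduction whose outcome does not depend on $\Delta$.

\begin{corollary}\label{cor:near}
For every $\rho\ge1$, there is an $O(\rho)$-round algorithm that w.h.p.\ computes a matching of a $\Delta$-regular graph in which every vertex has at most $n^{1/\rho}\polylog n$ unmatched neighbors. In particular, the fraction of unmatched vertices is at most $n^{1/\rho}\polylog n/\Delta$.
\end{corollary}

\subsection{Our Techniques}
\paragraph{Decomposition}
We partition the graph into clusters of diameter $O(\rho)$ so that each vertex is close to only $n^{O(1/\rho)}\log n$ of them. This uses the exponential shifts of Miller, Peng, and Xu~\cite{MPX13} with a large rate, as in~\cite{MPVX15}. Each cluster then splits its edges into bipartite expanders, which we call \emph{pieces}, and two kinds of leftover edges. The splitting is the standard recursion along sparse cuts~\cite{KVV04}, interleaved with rules that remove edges at vertices of small weight.

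\paragraph{Random partitioning}
Each vertex joins one random piece, and each piece matches the subgraph induced by the vertices that joined it. Partitioning the vertices at random among processors is a technique from massively parallel matching algorithms. It was introduced there by Czumaj et al.~\cite{CLMMOS18}, and Ghaffari et al.~\cite{GGKMR18} used rescaled edge weights in the induced subgraphs to estimate the loads of a fractional matching. In our setting the processors are the pieces, and the probabilities are given by $x$. Expansion ensures that the only obstacle to a perfect matching in a piece is a difference between the sizes of its two sides.

\paragraph{Balancing}
Independent choices make this difference about the square root of the size of the piece, which is too large. The central step of our algorithm cancels it. A small random set of vertices offers a second choice, and a small random matching of leftover edges may be switched on. Each cluster selects among these options, without consulting other clusters, so that its contribution to \emph{every} piece is within $\polylog n$ of a fixed target. A piece with $k$ vertices is affected by only about $\alpha k\, n^{O(1/\rho)}$ clusters, so its total error is small. A reserve of spare vertices absorbs that error.

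\section{Preliminaries}
\paragraph{Notation}
Logarithms are in base $2$, and $a_+=\max\{a,0\}$. We fix $\ell=\lceil C\log n\rceil$ for a sufficiently large constant $C$. In particular, $\ell\ge100$ and identifiers have $\ell$ bits. We will exclude $\poly(n)$ bad events, each of probability at most $\poly(n)e^{-\ell}$, so w.h.p.\ none of them occurs. For a function $c$ on vertices and a set $U$, we write $c(U)=\sum_{u\in U}c(u)$.

\paragraph{Graphs of Small Degree}
We use the following algorithm as a black box.

\begin{theorem}[\cite{BEPS16}, see also \cite{GHMN26}]\label{thm:beps}
In a graph with at most $n$ vertices and a known bound $d\ge2$ on the degrees, a maximal matching can be computed w.h.p.\ in $O(\log d+\poly(\log\log n))$ rounds.
\end{theorem}

\paragraph{Expansion}
In an edge-weighted graph, $\vol(U)$ is the sum of the weighted degrees of the vertices in $U$. A cut $(U,\bar U)$ is \emph{$\phi$-thin} if its weight is less than $\phi\min\{\vol(U),\vol(\bar U)\}$. By Cheeger's inequality~\cite{Chung97}, if a connected graph has no $\phi$-thin cut, then the second largest eigenvalue of its normalized adjacency matrix is at most $1-\phi^2/2$. For a bipartite graph, the same bound holds for all but the largest singular value of the normalized biadjacency matrix.

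\paragraph{Concentration Bounds}
We need the following forms of the Chernoff bound.

\begin{theorem}\label{thm:chernoff}
Let $Y$ be a sum of independent random variables with values in $[0,b]$, and let $\mu=\E Y$. For $t\ge0$ and $\delta\in[0,1]$:
\begin{enumerate}[(A)]
\item $\Pr[Y>2\mu+bt]\le e^{-t}$ and $\Pr[Y<\mu/2-bt]\le e^{-t}$.
\item $\Pr[|Y-\mu|>\delta\mu]\le2\exp(-\delta^2\mu/(3b))$.
\end{enumerate}
\end{theorem}
Part (A) follows from the inequalities $e^u\le1+2u$ and $e^{-u}\le1-u/2$ on $[0,1]$.

\begin{theorem}[Matrix Chernoff bound \cite{Tropp12}]\label{thm:matrix}
Let $Y$ be a sum of independent positive semidefinite $k\times k$ matrices, each of spectral norm at most $b$, and suppose that $\|\E Y\|\le\mu$. For $\delta\in[0,1]$, we have $\Pr[\|Y\|>(1+\delta)\mu]\le k\exp(-\delta^2\mu/(3b))$.
\end{theorem}

\section{Decomposing a Fractional Matching}\label{sec:decomposition}
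In this section and the next, we denote the fractional matching given in Theorem~\ref{thm:rounding} by $x^\circ$. We use the parameters
\begin{gather*}
 \gamma=\ell^{-3},\qquad \eps=\ell^{-4},\qquad \eta=\ell^{-5},\qquad
 K=\lceil \ell\, n^{1/(4\rho)}\rceil,\qquad J=K\ell^2,\\
 h=\frac1{J\ell^8},\qquad \beta=\frac{2K\ell^7\alpha}{h},\qquad
 \lambda=\ell^6\beta,\qquad \tau=\frac{2\ell^2J\lambda}{h}.
\end{gather*}
Then $\tau=4K^4\ell^{37}\alpha=O(\alpha n^{1/\rho}\ell^{41})$. If $\tau>1/4$, Theorem~\ref{thm:rounding} holds with $T=V$. We therefore assume that $\tau\le1/4$, which implies $\lambda\le h$.

We discard the edges with $x^\circ_e<\alpha/n$, and give each remaining edge the \emph{weight} $x_e=(1-\tau)x^\circ_e$. Discarded edges are still available for communication. We have
\begin{equation}\label{eq:scaled}
 \frac{\alpha}{2n}\le x_e\le\alpha
 \qquad\text{and}\qquad
 x^\circ(v)-2\tau\le x(v)\le1-\tau .
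\end{equation}

\subsection{Clusters}
The following lemma is a standard property of exponential shifts~\cite{MPX13,MPVX15}. We include the proof for completeness.

\begin{lemma}\label{lem:clusters}
In $O(\rho)$ rounds one can partition $V$ into clusters so that w.h.p.\ any two vertices of a cluster are at distance $O(\rho)$ in $G$, and every ball of radius $4$ in $G$ meets at most $K$ clusters.
\end{lemma}
\begin{proof}
Each vertex $c$ draws an exponential random variable $r_c$ of rate $\nu=(\ln n)/(32\rho)$. Vertex $u$ joins the cluster of the vertex $c$ that maximizes $r_c-\dist(c,u)$. W.h.p.\ every $r_c$ is at most $\ell/\nu=O(\rho)$. Then the maximizer is within this distance of $u$, and $u$ finds it in $O(\rho)$ rounds.

Fix a vertex $w$, and consider the values $r_c-\dist(c,w)$ over the component of $w$. If the cluster of $c$ meets the ball of radius $4$ around $w$, then the value of $c$ is within $8$ of the largest value. Suppose that there are more than $K$ values. Condition on which $K$ vertices have the largest values and on the next value $y$. By memorylessness, each of these $K$ values exceeds $y+8$ independently with probability at least $e^{-8\nu}=n^{-1/(4\rho)}$. So more than $K$ values are within $8$ of the largest with probability at most $(1-n^{-1/(4\rho)})^K\le e^{-\ell}$.
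\end{proof}

From now on we fix a clustering with these properties. An edge is \emph{owned} by the cluster of its endpoint with the smaller identifier.

\subsection{Pieces, Sparse Edges, and Light Edges}
Every cluster collects the edges that it owns and runs the procedure below. Here $d(v)$ is the weighted degree of $v$ in the current graph $H$.

\begin{mdframed}
\textbf{\textsc{Decompose}}
\begin{enumerate}[(1)]
\item Group the owned edges into $\ell$ classes, according to the first bit in which the identifiers of their endpoints differ. Each class is a bipartite graph.
\item Process each class in \emph{layers}. The graph $H$ of the first layer is the whole class. In a layer, apply the following rules to $H$ for as long as one of them applies.
\begin{enumerate}[(a)]
\item If an edge $uv$ has $d(u)<h$ and $d(v)<h$, remove it and call it \emph{sparse}.
\item If a vertex $u$ has $0<d(u)<\lambda$, remove its edges, direct them away from $u$, and call them \emph{light}.
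\item If a component of $H$ has a $\frac1{4\ell}$-thin cut, move the edges of the cut to the next layer.
\end{enumerate}
The components that still have edges at the end of a layer are \emph{pieces}.
\end{enumerate}
Once all clusters have finished, each vertex whose incoming light edges have total weight less than $h$ relabels those edges as sparse.
\end{mdframed}

Let $\cP$ be the set of all pieces. Pieces are edge-disjoint, so $|\cP|\le n^2$. We denote the sides of a piece $P$ by $A_P$ and $B_P$, where $|A_P|\le|B_P|$, and the weighted degree of $v$ in $P$ by $x_P(v)$. For a vertex $v$, let $s_v$, $y_v$, and $o_v$ be the total weights of its sparse edges, its incoming light edges, and its outgoing light edges, respectively. Then
\begin{equation}\label{eq:split}
 x(v)=s_v+y_v+o_v+\sum_{P\ni v}x_P(v).
\end{equation}

\subsection{Analysis}
\begin{lemma}\label{lem:decomposition}
The decomposition takes $O(\rho)$ rounds and has the following properties.
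\begin{enumerate}[(A)]
\item Each vertex $v$ lies in at most $J$ pieces, and satisfies $s_v\le3\ell^{-8}$ and $o_v\le J\lambda$. Moreover, $y_v=0$ or $y_v\ge h$.
\item In a piece $P$, every vertex has $x_P(v)\ge\lambda$, and every edge has an endpoint with $x_P(v)\ge h$. All singular values of the normalized biadjacency matrix of $P$, except for the largest, are at most $1-\gamma$.
\item For each piece $P$ we have $|B_P|\ge h/\alpha$, and at most $2K|B_P|\alpha/h$ clusters contain a vertex of $P$ or a neighbor of one.
\end{enumerate}
\end{lemma}
\begin{proof}
The round bound follows from Lemma~\ref{lem:clusters}.

\paragraph{Number of layers}
Consider a layer of initial total weight $w$. When rule (c) is applied, charge the weight of the cut to its side of smaller volume. Each vertex on that side pays at most $1/(4\ell)$ times its initial degree in the layer, and the volume of its component drops by a factor of at least $2$. Volumes never increase, and by~\eqref{eq:scaled} a nonzero volume lies between $\alpha/(2n)$ and $n^2\alpha$. So a vertex is charged at most $\ell$ times, and the next layer has weight at most $w/2$. Hence a class has at most $\ell$ layers.

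\paragraph{Part (A)}
The edges at $v$ are owned by at most $K$ clusters. So $v$ appears in at most $K\ell^2=J$ layers, and it lies in at most one piece in each. Within a layer, the edges directed away from $v$ have weight less than $\lambda$. The edges at $v$ removed by rule (a) have weight less than $h$, because all of them are present when the first one is removed. The final relabeling adds at most $h+J\lambda$ to $s_v$. Thus $s_v\le3Jh=3\ell^{-8}$. The claim on $y_v$ holds because of the relabeling.

\paragraph{Part (B)}
No rule applies to a piece. The spectral bound follows from Cheeger's inequality, since $1/(32\ell^2)\ge\gamma$.

\paragraph{Part (C)}
Call a vertex of $P$ \emph{heavy} if $x_P(v)\ge h$. A heavy vertex exists, and each heavy vertex has at least $h/\alpha$ neighbors in $P$. These lie on one side, so $|B_P|\ge h/\alpha$. Take a maximal set $I$ of heavy vertices whose neighborhoods in $P$ are pairwise disjoint. Then $|I|\le2|B_P|\alpha/h$. Every heavy vertex is within distance $2$ of $I$, and by (B) every vertex of $P$ is within distance $3$ of $I$. So the balls of radius $4$ around the vertices of $I$ cover $P$ and its neighbors. Each of these balls meets at most $K$ clusters.
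\end{proof}

\section{Rounding the Fractional Matching}\label{sec:rounding}
This section proves Theorem~\ref{thm:rounding}. Section~\ref{sec:attempt} motivates the algorithm and is not used in the proofs. Section~\ref{sec:algorithm} states the algorithm, and Section~\ref{sec:analysis} analyzes it.

\subsection{A First Attempt}\label{sec:attempt}
Suppose that the graph is $\Delta$-regular and that all edges lie in pieces. Let each vertex $v$ join piece $P$ with probability $x_P(v)$. The subgraph induced in $P$ is then an expander, with a natural fractional matching that is almost perfect.

\paragraph{The Issue with Independent Choices}
If a piece receives about $\Delta$ vertices, then its sides differ by about $\sqrt\Delta$, and this many vertices stay unmatched. The remaining graph can have degree about $\sqrt\Delta$, which saves only a factor of $2$ in Theorem~\ref{thm:beps}. We cannot repeat the step, since the remaining graph is no longer regular. We also cannot ignore the sparse and light edges, since their total weight can be far larger than the loss that we can afford.

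\paragraph{The Remedy}
We let the clusters modify a small fraction of the random choices, and we let them decide which sparse edges enter the matching. The fraction is large enough to cancel the fluctuations, and small enough to preserve expansion.

\subsection{Our Actual Algorithm}\label{sec:algorithm}
Each vertex $v$ has the following distribution over \emph{roles}.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
role & available for & probability\\\hline
member of $P$ & each piece $P$ with $v\in A_P$ & $x_P(v)/(1-s_v)$\\
member of $P$ & each piece $P$ with $v\in B_P$ & $(x_P(v)-\beta)/(1-s_v)$\\
client & & $y_v/(1-s_v)$\\
spare for $P$ & each piece $P$ with $v\in B_P$ & $8\beta$\\
spare for $u$ & each light edge directed from $v$ to $u$ & $\ell^2x_{vu}/h$\\
idle & & the remainder
\end{tabular}
\end{center}
Members and clients are \emph{active}; the other roles are \emph{passive}. This is a valid distribution. Indeed, $x_P(v)\ge\lambda>\beta$. By~\eqref{eq:scaled} and~\eqref{eq:split}, the active roles have total probability at most $(x(v)-s_v)/(1-s_v)\le x(v)\le1-\tau$. The spare roles have total probability at most $8\beta J+\ell^2J\lambda/h\le\tau$.

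To a role $\sigma$ of a vertex $v$ we attach a vector $z_v(\sigma)\in\mathbb R^{\cP}$. If the role is ``member of $P$'', the vector is the unit vector $\mathbf e_P$ when $v\in A_P$, and $-\mathbf e_P$ when $v\in B_P$. For all other roles it is zero. Let $a_v$ be the expectation of this vector for a random role. For a cluster $Q$, let $S_Q$ be the set of sparse edges that it owns, and define its \emph{target}
\[
 t_Q=\sum_{v\in Q}a_v-\sum_{uv\in S_Q}x_{uv}\,(a_u+a_v).
\]
All random choices in the following algorithm are made independently.

\begin{mdframed}
\textbf{\textsc{Balanced-Rounding}}
\begin{enumerate}[(1)]
\item Compute the clusters and run \textsc{Decompose}.
\item Each vertex $v$ draws a first role $\sigma_v$ and a second role $\sigma'_v$. It becomes \emph{flexible} with probability $\eta$.
\item Each sparse edge $e$ is \emph{marked} with probability $8\ell^2x_e$. Each vertex that has a marked edge and is not flexible points to a uniformly random one of its marked edges. An edge is a \emph{candidate} if both endpoints point to it. Let $Z$ consist of the flexible vertices and the endpoints of marked edges.
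\item\label{step:balance} Each cluster $Q$ has the following \emph{switches}.
\begin{enumerate}[(a)]
\item One for each flexible $v\in Q$, with vector $z_v(\sigma'_v)-z_v(\sigma_v)$. Using it gives $v$ its second role.
\item One for each candidate $uv\in S_Q$, with vector $-z_u(\sigma_u)-z_v(\sigma_v)$. Using it adds $uv$ to the matching and leaves $u$ and $v$ without a role.
\end{enumerate}
Let $f_Q$ be $\sum_{v\in Q}z_v(\sigma_v)$ plus the vectors of the switches used. The cluster uses a set of switches that minimizes $\|f_Q-t_Q\|_\infty$. All vertices not affected by a used switch keep their first role.
\item\label{step:pieces} For each piece $P$, let $i_P$ be the number of its members in $A_P$ minus the number of its members in $B_P$. The owner of $P$ takes these members, together with any $i_P$ spares for $P$ outside $Z$, and adds a perfect matching of them in $P$.
\item\label{step:clients} Each client $v$ is matched to any spare for $v$ outside $Z$.
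\end{enumerate}
\end{mdframed}

\subsection{Analysis}\label{sec:analysis}
\paragraph{Roadmap}
We must show that Steps~\ref{step:pieces} and~\ref{step:clients} can be carried out. Section~\ref{sec:basic} shows that there are enough spares. Section~\ref{sec:balance} shows that $i_P$ is nonnegative and small. Section~\ref{sec:hall} shows that the perfect matchings exist, and Section~\ref{sec:finish} completes the proof. The decomposition is fixed throughout.

\subsubsection{Switches and spares}\label{sec:basic}
\begin{observation}\label{obs:disjoint}
Distinct switches affect disjoint sets of vertices, all of which lie in $Z$. W.h.p., every vertex has at most $\ell$ marked edges.
\end{observation}
\begin{proof}
A vertex points to at most one edge, and a flexible vertex points to none. The expected number of marked edges at $v$ is $8\ell^2s_v\le24\ell^{-6}\le\eta$. By Theorem~\ref{thm:chernoff}(A), their number is w.h.p.\ at most $\ell+2\eta<\ell+1$.
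\end{proof}

\begin{observation}\label{obs:Z}
Let $c:V\to[0,b]$ be a function that depends only on the roles drawn. Then w.h.p.\ $c(Z)\le4\eta\, c(V)+2b\ell$.
\end{observation}
\begin{proof}
The set $Z$ is independent of the roles, so we may treat $c$ as fixed. We have
\[
 c(Z)\le\sum_{v\text{ flexible}}c(v)+\sum_{uv\text{ marked}}\big(c(u)+c(v)\big).
\]
The right side is a sum of independent terms in $[0,2b]$, with expectation at most $2\eta\,c(V)$. Apply Theorem~\ref{thm:chernoff}(A).
\end{proof}

\begin{lemma}\label{lem:spares}
W.h.p., every piece $P$ has at least $2\beta|B_P|$ spares outside $Z$, and every vertex $v$ with $y_v>0$ has a spare outside $Z$.
\end{lemma}
\begin{proof}
Let $\mu$ be the expected number of vertices whose first role is the spare role in question. For a piece, $\mu=8\beta|B_P|\ge8\beta h/\alpha\ge\ell^2$. For a vertex, $\mu=\ell^2y_v/h\ge\ell^2$. W.h.p.\ the actual number is at least $\mu/2-\ell\ge\mu/3$. By Observation~\ref{obs:Z}, at least $(1-4\eta)\mu/3-2\ell\ge\mu/4$ of these vertices lie outside $Z$, and they keep their first role.
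\end{proof}

\subsubsection{Balancing the pieces}\label{sec:balance}
The next lemma is the heart of the analysis. Its bound does not depend on the size of the cluster or on the number of pieces that the cluster affects.

\begin{lemma}[Balancing]\label{lem:balance}
W.h.p., every cluster $Q$ achieves $\|f_Q-t_Q\|_\infty\le\ell^7$.
\end{lemma}
\begin{proof}
Fix $Q$. Let $w_1,w_2,\dots$ be the vectors of its switches, and let $w_0=\sum_{v\in Q}z_v(\sigma_v)-t_Q$. For $\theta\in\mathbb R^{\cP}$ define
\[
 \Phi(\theta)=\ip{\theta}{w_0}+\sum_{i\ge1}\ip{\theta}{w_i}_+ .
\]
This is the support function of the polytope $\mathcal Z=\{w_0+\sum_{i\ge1}\xi_iw_i:\ 0\le\xi_i\le1\}$. Put $L=4\ell^6+5\ell^2$. We will show that w.h.p.
\begin{equation}\label{eq:dual}
 \Phi(\theta)\ge-L\|\theta\|_1\qquad\text{for all }\theta .
\end{equation}
By the separation theorem, $\mathcal Z$ then contains a point of $\ell_\infty$-norm at most $L$. Afterwards we round the coefficients of that point.

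\paragraph{Reduction to sign vectors}
For $r>0$, let $\psi_r(a)=\operatorname{sign}(a)\cdot\one[|a|>r]$, and let $\theta^r$ be obtained by applying $\psi_r$ to each coordinate of $\theta$. Then $\theta=\int_0^\infty\theta^r\,dr$ and $\|\theta\|_1=\int_0^\infty\|\theta^r\|_1\,dr$. Every $w_i$ with $i\ge1$ is a difference $z-z'$ of two vectors from $\{0\}\cup\{\pm\mathbf e_P:P\in\cP\}$. For such a vector $z$ we have $\ip{\theta^r}{z}=\psi_r(\ip{\theta}{z})$. Since $\psi_r$ is nondecreasing,
\[
 (a-b)_+=\int_0^\infty\big(\psi_r(a)-\psi_r(b)\big)_+\,dr\qquad\text{for all reals }a,b.
\]
Therefore $\Phi(\theta)=\int_0^\infty\Phi(\theta^r)\,dr$, and it suffices to prove~\eqref{eq:dual} for $\theta\in\{0,\pm1\}^{\cP}$.

Fix such a $\theta$ with $k\ge1$ nonzero coordinates, and let $t=k\ell$. Write $X_v=\ip{\theta}{z_v(\sigma_v)}$ and $X'_v=\ip{\theta}{z_v(\sigma'_v)}$. These are independent and identically distributed, take values in $\{0,\pm1\}$, and have mean $\mu_v=\ip{\theta}{a_v}$. We have $\Phi(\theta)=\Phi_1+\Phi_2$, where
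\begin{align*}
 \Phi_1&=\sum_{v\in Q}Y_v,\qquad Y_v=X_v-\mu_v+\one[v\text{ flexible}]\,(X'_v-X_v)_+,\\
 \Phi_2&=\sum_{uv\in S_Q}x_{uv}(\mu_u+\mu_v)+\sum_{uv\in S_Q}\one[uv\text{ candidate}]\,(-X_u-X_v)_+ .
\end{align*}

\paragraph{Flexible vertices}
The variables $Y_v$ are independent. Since $|X'_v-X_v|\le2$,
\[
 \E Y_v=\frac\eta2\,\E|X'_v-X_v|\ge\frac\eta4\,\E(X'_v-X_v)^2=\frac\eta2\Var X_v .
\]
Also, $Y_v$ always equals $X_v-\mu_v$ or $X'_v-\mu_v$. Hence $|Y_v|\le2$ and $\E Y_v^2\le2\Var X_v$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we get
\[
 \E e^{-\eta Y_v/4}\le1-\frac{\eta^2}{8}\Var X_v+\frac{\eta^2}{8}\Var X_v=1 .
\]
By Markov's inequality, $\Phi_1\ge-4t/\eta$ except with probability $e^{-t}$.

\paragraph{Sparse edges}
For $e=uv\in S_Q$, let $g_e=\E(-X_u-X_v)_+\in[0,2]$, and let $\Gamma=\sum_{e\in S_Q}x_eg_e$. Since $g_e\ge-\mu_u-\mu_v$, the first sum in $\Phi_2$ is at least $-\Gamma$. Let $\Gamma'$ be the sum of $g_e$ over the marked edges of $S_Q$. Its expectation is $8\ell^2\Gamma$, so by Theorem~\ref{thm:chernoff}(A),
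\[
 \Gamma'\ge4\ell^2\Gamma-2t
\]
except with probability $e^{-t}$.

Now condition on the marks, and assume that every vertex has at most $\ell$ marked edges. This is a single event of high probability, the same for all $\theta$. A marked edge becomes a candidate with probability at least $(1-\eta)^2/\ell^2\ge1/(2\ell^2)$, independently of the roles. So the second sum in $\Phi_2$ has conditional expectation at least $\Gamma'/(2\ell^2)$. Split the marked edges of $S_Q$ into at most $2\ell$ matchings. The term of an edge depends only on the random choices of its endpoints, so the terms within one matching are independent. They lie in $[0,2]$. We apply Theorem~\ref{thm:chernoff}(A) to each matching. Except with probability $2\ell e^{-t}$, the second sum is at least
\[
 \frac{\Gamma'}{4\ell^2}-4\ell t\ \ge\ \Gamma-5\ell t .
\]
Hence $\Phi_2\ge-5\ell t$.

\paragraph{Union bound}
Together, these bounds give $\Phi(\theta)\ge-4t/\eta-5\ell t=-Lk$, with failure probability at most $(2\ell+2)e^{-k\ell}$. There are at most $(2n^2)^k$ sign vectors with $k$ nonzero coordinates, and at most $n$ clusters. Summing over $k\ge1$ proves that w.h.p.\ \eqref{eq:dual} holds for all clusters.

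\paragraph{Rounding the coefficients}
Take $\xi$ with entries in $[0,1]$ and $\|w_0+\sum_i\xi_iw_i\|_\infty\le L$. We round it by the argument of Beck and Fiala~\cite{BF81}. Call an index $i$ \emph{open} if $0<\xi_i<1$. Call a coordinate $P$ \emph{tight} if $\sum_{i\text{ open}}|w_i(P)|>2$. Since $\|w_i\|_1\le2$ for $i\ge1$, there are fewer tight coordinates than open indices, as long as some index is open. So we can move the open entries of $\xi$, keeping all tight coordinates of $\sum_i\xi_iw_i$ unchanged, until one more entry becomes integral. We repeat this until no index is open. After a coordinate stops being tight, it changes by at most $2$ in total. We obtain a set of switches with error at most $L+2\le\ell^7$.
\end{proof}

\begin{lemma}\label{lem:imbalance}
W.h.p., every piece $P$ has $0\le i_P\le2\beta|B_P|$.
\end{lemma}
\begin{proof}
The switches affect disjoint sets of vertices, so $i_P=\sum_Qf_Q(P)$. Every sparse edge has exactly one owner, so
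\[
 \sum_Qt_Q(P)=\sum_v(1-s_v)\,a_v(P)=\sum_{v\in A_P}x_P(v)-\sum_{v\in B_P}\big(x_P(v)-\beta\big)=\beta|B_P| .
\]
If $Q$ contains neither a vertex of $P$ nor a neighbor of one, then $f_Q(P)=t_Q(P)=0$. By Lemma~\ref{lem:decomposition}(C) and Lemma~\ref{lem:balance},
\[
 \big|\,i_P-\beta|B_P|\,\big|\le\ell^7\cdot\frac{2K|B_P|\alpha}{h}=\beta|B_P| .\qedhere
\]
\end{proof}

\subsubsection{Perfect matchings inside the pieces}\label{sec:hall}
Fix a piece $P$. We write $A=A_P$, $B=B_P$, and $d_v=x_P(v)$, and we let $m=\sum_{u\in A}d_u=\sum_{v\in B}d_v$. Define the rescaled weights
\[
 W_{uv}=W_{vu}=\frac{x_{uv}}{d_ud_v}
\]
for the edges $uv$ of $P$, and set $W_{uv}=0$ for all other pairs. For sets of vertices, $W(v,U)$ and $W(U,U')$ denote the corresponding sums of entries. Let $\omega=\ell^{-13}$. By Lemma~\ref{lem:decomposition}(B), $W_{uv}\le\alpha/(h\lambda)\le\omega$. Moreover, $\sum_ud_uW_{uv}=1$ for every vertex $v$ of $P$, which also implies $1/m\le\omega$.

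The \emph{test functions} are the functions $u\mapsto W_{uv}$, one for each vertex $v$ of $P$, together with $\one_A/m$ and $\one_B/m$. Each test function $c$ takes values in $[0,\omega]$, is supported on one side of $P$, and satisfies $\sum_ud_uc(u)=1$.

Let $U_0$ and $U_1$ be the sets of vertices whose first and second role, respectively, is ``member of $P$''. Let $U$ be the set of vertices that $P$ tries to match in Step~\ref{step:pieces}. Since $\beta\le\ell^{-6}d_v$ and $s_v\le3\ell^{-8}$, each vertex $v$ of $P$ belongs to $U_0$ independently with a probability
\begin{equation}\label{eq:p}
 p_v\in[(1-\eps)d_v,\ (1+\eps)d_v].
\end{equation}
The same holds for $U_1$. We first show that $U$ is a small perturbation of $U_0$, whichever switches and spares are chosen.

\begin{lemma}\label{lem:tests}
W.h.p., every test function $c$ satisfies $|c(U_0)-1|\le3\eps$ and $c(U\triangle U_0)\le2\eps$.
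\end{lemma}
\begin{proof}
By~\eqref{eq:p}, the expectations of $c(U_0)$ and $c(U_1)$ lie in $[1-\eps,1+\eps]$. Since $\eps^2/\omega=\ell^5$, Theorem~\ref{thm:chernoff}(B) with $\delta=\eps$ shows that w.h.p.\ both sums are within $3\eps$ of $1$.

Let $R$ be the set of vertices whose first role is ``spare for $P$''. Vertices outside $Z$ keep their first role, so
\[
 U\triangle U_0\subseteq\big(Z\cap(U_0\cup U_1)\big)\cup R .
\]
Apply Observation~\ref{obs:Z} to the restriction of $c$ to $U_0\cup U_1$, which has total at most $3$. It gives $c(Z\cap(U_0\cup U_1))\le12\eta+2\omega\ell\le\eps$. Next, $\E\,c(R)\le8\beta\sum_uc(u)\le8\beta/\lambda=8\ell^{-6}$. So w.h.p.\ $c(R)\le16\ell^{-6}+\omega\ell\le\eps$.
\end{proof}

Next we show that $U_0$ inherits the expansion of $P$. Let $A_0=A\cap U_0$ and $B_0=B\cap U_0$.

\begin{lemma}\label{lem:mixing}
W.h.p., all sets $X\subseteq A_0$ and $Y\subseteq B_0$ satisfy
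\[
 W(X,Y)\le(1-\gamma+3\eps)\sqrt{|X||Y|}+\frac{\gamma|X||Y|}{m}.
\]
\end{lemma}
\begin{proof}
Let $F$ be the $A\times B$ matrix with entries $F_{uv}=W_{uv}-\gamma/m$. It suffices to show that its submatrix $F[A_0,B_0]$ has spectral norm at most $1-\gamma+3\eps$. Note that $|F_{uv}|\le\omega$ and $|F_{uv}|\le W_{uv}+1/m$.

Let $D_A$ and $D_B$ be the diagonal matrices of the degrees $d_v$ on the two sides. The normalized biadjacency matrix of $P$ has entries $\sqrt{d_u}\,W_{uv}\sqrt{d_v}$. Its largest singular value is $1$, with singular vectors $(\sqrt{d_u/m})_{u\in A}$ and $(\sqrt{d_v/m})_{v\in B}$. The matrix $D_A^{1/2}FD_B^{1/2}$ is obtained from it by lowering this singular value to $1-\gamma$. By Lemma~\ref{lem:decomposition}(B),
\[
 \big\|D_A^{1/2}FD_B^{1/2}\big\|\le1-\gamma .
\]

\paragraph{Sampling the rows}
Let $b_u$ be row $u$ of $FD_B^{1/2}$, viewed as a column vector. Then $\|b_u\|^2\le\omega\sum_{v\in B}d_v(W_{uv}+1/m)=2\omega$. By~\eqref{eq:p}, the expectation of $\sum_{u\in A_0}b_ub_u^{\mathsf T}$ has norm at most $(1+\eps)(1-\gamma)^2$. Theorem~\ref{thm:matrix} with $\delta=\eps$ gives, w.h.p.,
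\begin{equation}\label{eq:rows}
 \big\|F[A_0,B]\,D_B^{1/2}\big\|^2\le(1+\eps)^2(1-\gamma)^2 .
\end{equation}

\paragraph{Sampling the columns}
Fix a set $A_0$ for which~\eqref{eq:rows} holds and for which $c(A_0)\le1+3\eps$ for all test functions supported on $A$. This is the case w.h.p., by Lemma~\ref{lem:tests}, and $B_0$ is independent of $A_0$. Let $b'_v$ be column $v$ of $F[A_0,B]$. Then $\|b'_v\|^2\le\omega\,(W(v,A_0)+|A_0|/m)\le3\omega$. By~\eqref{eq:p} and~\eqref{eq:rows}, the expectation of $\sum_{v\in B_0}b'_v(b'_v)^{\mathsf T}$ has norm at most $(1+\eps)^3(1-\gamma)^2$. A second application of Theorem~\ref{thm:matrix} shows that w.h.p.
\[
 \|F[A_0,B_0]\|\le(1+\eps)^2(1-\gamma)\le1-\gamma+3\eps .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:hall}
W.h.p., for every piece $P$, there are enough spares to form the set $U$ in Step~\ref{step:pieces}, and the subgraph of $P$ induced by $U$ has a perfect matching.
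\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:spares} and~\ref{lem:imbalance}, $i_P\ge0$ and there are at least $i_P$ spares outside $Z$. They lie in $B$, so $|U\cap A|=|U\cap B|$. Call this number $N$. By Lemma~\ref{lem:tests}, we have $N\le(1+5\eps)m\le3m/2$, and $W(v,U)\ge1-5\eps$ for every vertex $v$ of $P$.

Suppose that there is no perfect matching. By Hall's theorem, there is a set $X\subseteq U\cap A$ whose neighborhood $Y$ in $U\cap B$ satisfies $|Y|<|X|$. If $|Y|>N/2$, we replace $(X,Y)$ by $((U\cap B)\setminus Y,\ (U\cap A)\setminus X)$. In either case, $X$ and $Y$ lie on opposite sides, $Y$ contains all neighbors of $X$ in $U$, and $|Y|<|X|$ and $|Y|\le N/2$.

Let $k=|Y|$. Then $k\le3m/4$, and $k\ge1$ because every vertex has a neighbor in $U$. Shrink $X$ to size $k$. On the one hand,
\[
 W(X,Y)=W(X,U)\ge(1-5\eps)k .
\]
On the other hand, Lemma~\ref{lem:tests} gives $W(X\setminus U_0,Y)\le2\eps k$ and $W(X,Y\setminus U_0)\le2\eps k$. By Lemma~\ref{lem:mixing},
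\[
 W(X,Y)\le4\eps k+(1-\gamma+3\eps)k+\frac{\gamma k^2}{m}\le\Big(1-\frac\gamma4+7\eps\Big)k .
\]
The two bounds imply $\gamma\le48\eps$, which is false for $\ell\ge100$.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:rounding}}\label{sec:finish}
\paragraph{Round complexity}
Apart from communication between neighbors, the algorithm consists of the clustering and of three steps in which a cluster gathers data from its vertices and their neighbors: \textsc{Decompose}, Step~\ref{step:balance}, and Step~\ref{step:pieces}. Each takes $O(\rho)$ rounds.

\paragraph{Correctness}
By Lemmas~\ref{lem:spares} and~\ref{lem:hall}, w.h.p.\ Steps~\ref{step:pieces} and~\ref{step:clients} succeed. After Step~\ref{step:balance}, every vertex either is covered by exactly one chosen sparse edge or has exactly one role. A role allows a vertex to be used by only one piece or only one client edge. Hence the output is a matching, and it covers every vertex except possibly those whose final role is passive.

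\paragraph{The set $T$}
Put $v$ in $T$ if $\sigma_v$ is passive, or if $v$ is flexible and $\sigma'_v$ is passive. Then $T$ contains all unmatched vertices, and given the clustering these events are independent. Let $j_v\le J$ be the number of pieces with $v\in B_P$. By~\eqref{eq:split}, a random role of $v$ is passive with probability
\[
 \frac{1-x(v)+o_v+\beta j_v}{1-s_v}\le\frac{1-x^\circ(v)+3\tau}{1-3\ell^{-8}} ,
\]
where we used~\eqref{eq:scaled} and $o_v+\beta j_v\le2J\lambda\le\tau$. Multiplying by $1+\eta$, we see that $v\in T$ with probability at most
\[
 q_v=\min\Big\{1,\ \Big(1+\frac1\ell\Big)\big(1-x^\circ(v)\big)+4\tau\Big\}.
\]
Finally, we add vertices to $T$ independently so that each probability is exactly $q_v$. If the clustering fails the conclusion of Lemma~\ref{lem:clusters}, we draw $T$ afresh with these probabilities. Then $T$ has the same product distribution for every clustering. Since $\tau=O(\alpha n^{1/\rho}\ell^{41})$, the theorem follows. \qed

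\section{Maximal Matching}\label{sec:maximal}
We now derive our main theorem. The following lemma turns the rounding into a degree reduction.

\begin{lemma}\label{lem:reduction}
Let $G$ have maximum degree $\Delta\ge1$, and let $V_s$ be the set of vertices of degree at least $\Delta-s$. In $O(\rho)$ rounds one can compute a matching such that w.h.p.\ every vertex has at most $d=4s+n^{1/\rho}\polylog n$ unmatched neighbors in $V_s$.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:rounding} with $x_e=\alpha=1/\Delta$. A vertex $v\in V_s$ has $1-x(v)\le s/\Delta$, so it lies in $T$ with probability at most $(2s+n^{1/\rho}\polylog n)/\Delta$. These events are independent, and every vertex has at most $\Delta$ neighbors. The claim follows from Theorem~\ref{thm:chernoff}(A).
\end{proof}

Corollary~\ref{cor:near} is the case $s=0$ for a regular graph. Its last sentence follows by counting the pairs that consist of a vertex and an unmatched neighbor.

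\thmMain*
\begin{proof}
It suffices to prove the second statement, since a regular graph has $s=0$ and its vertices know $\Delta$. Apply Lemma~\ref{lem:reduction} with $\rho=\lceil\sqrt{\log n}\rceil$, and delete the matched vertices. Every remaining vertex has at most $d=4s+2^{O(\sqrt{\log n})}$ remaining neighbors in $V_s$.

\paragraph{Removing high degrees}
Every edge has an endpoint in $V_s$, so the remaining vertices outside $V_s$ have degree at most $d$. Each of them that is not isolated proposes to a uniformly random remaining neighbor. Each vertex that receives a proposal accepts one, and the matched vertices are deleted. A vertex of $V_s$ with at least $d\ell$ remaining neighbors outside $V_s$ receives no proposal with probability at most $(1-1/d)^{d\ell}\le e^{-\ell}$. So after $O(1)$ rounds, the remaining graph w.h.p.\ has maximum degree at most $d(\ell+1)$.

\paragraph{Finishing}
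Theorem~\ref{thm:beps} computes a maximal matching of the remaining graph in
\[
 O\big(\log(d\ell)+\poly(\log\log n)\big)=O\big(\sqrt{\log n}+\log(s+1)\big)
\]
rounds. Its union with the edges chosen earlier is a maximal matching of $G$.
\end{proof}

\end{document}
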